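\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,a4,hyperref}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
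\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks

\title[Chern--Simons--Schr\"odinger multi-solitons]{Multi-solitons and multi-point blow-up for the self-dual Chern--Simons--Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve two existence problems for the self-dual Chern--Simons--Schr\"odinger equation in the plane, without any symmetry assumption. The first result states that for any finite family of Jackiw--Pi solitons, of arbitrary degrees and shapes, and any distinct velocities, there is a solution converging in $H^1$ to the sum of the boosted solitons as $t\to\infty$. This answers a question left open by Kim, Kwon and Oh. The second result states that a finite-energy solution can collapse at prescribed points, with prescribed pseudoconformal profiles, if and only if each profile has finite variance, which is a condition on the degree of a Wronskian. The proofs turn the representation of a soliton by a Wronskian and a superpotential, due to Ataei, Lundholm and Nguyen, into a time-dependent ansatz. No spectral information on the linearized equation is needed.
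\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and main results}

This paper treats two questions about the dynamics of self-dual Chern--Simons vortices, answered in Theorems~\ref{thm:multi} and~\ref{thm:blowup}. The first is whether several solitons can coexist for all large times. The second is whether several of them can collapse at the same instant. The questions are linked by the pseudoconformal symmetry, and both answers rest on the description of the zero-energy states by pairs of polynomials in \cite{ALN}.

\subsection{The multi-soliton problem}

Points and real vectors of $\R^2$ are identified with complex numbers, $x\leftrightarrow z=x_1+\ii x_2$, and $x^\perp=(-x_2,x_1)$. The self-dual Chern--Simons--Schr\"odinger equation in the Coulomb gauge is
\begin{equation}\label{eq:css}
\begin{gathered}
\ii(\partial_t+\ii A_0)u+D\cdot Du+|u|^2u=0,\qquad D=\nabla+\ii\bA,\\
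\div\bA=0,\qquad \curl\bA=-\tfrac12|u|^2,\qquad \partial_t\bA-\nabla A_0=\Im(\bar uDu)^\perp ,
\end{gathered}
\end{equation}
where $A_0$ and $\bA$ are the decaying solutions of the equations in the second line. With $D_\pm=D_1\pm\ii D_2$, the conserved energy is a square:
\[
\cE[u]=\int_{\R^2}\Big(|Du|^2-\frac12|u|^4\Big)=\int_{\R^2}|D_+u|^2 .
\]

\begin{definition}[Jackiw--Pi solitons]\label{def:sol}
A \textbf{soliton of degree} $n\ge1$ is a function
\[
S=\frac{W}{|P|^2+|Q|^2},\qquad W:=\sqrt8\,(P'Q-PQ'),
\]
where $P,Q$ are coprime complex polynomials, $P$ is monic of degree $n$, and $0\le\deg Q<n$.
\end{definition}

These static solutions of \eqref{eq:css} go back to Jackiw and Pi \cite{JP1,JP2}. Ataei, Lundholm and Nguyen \cite[Theorem~2 and Section~3.5]{ALN} proved that they are exactly the nonzero $u\in H^1$ with $\cE[u]=0$, and that $\int|S|^2=8\pi n$. (Their normalization is converted to ours by complex conjugation and multiplication by $\sqrt{4\pi\beta}$, where $\beta=2n$.) The solitons of degree $n$ form a $4n$-dimensional manifold, the $n$-th nonlinear Landau level, which is invariant under translations, dilations and phase rotations. Since $\deg W=n+\deg Q-1$, every soliton is $O(|z|^{-2})$ at infinity, and the generic one decays no faster.

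By Galilean invariance each soliton can be set in motion. Our first result is that any number of them can move together.

\begin{maintheorem}[Multi-solitons]\label{thm:multi}
Let $S_1,\dots,S_N$ be arbitrary solitons and let $v_1,\dots,v_N\in\R^2$ be pairwise distinct. Put
\[
R_k(t,x):=e^{\ii\vartheta_k}S_k(x-v_kt),\qquad \vartheta_k:=\tfrac12v_k\cdot x-\tfrac14|v_k|^2t .
\]
Then there are $T_0,C_0>0$ and a solution $u\in C([T_0,\infty);H^1)$ of \eqref{eq:css} such that
\begin{equation}\label{eq:main}
\Big\|u(t)-\sum_{k=1}^NR_k(t)\Big\|_{H^1}\le C_0\,t^{-1/10}\qquad\text{for all } t\ge T_0 .
\end{equation}
\end{maintheorem}

The proof is given in Section~\ref{sec:multi}. Note that the long-range gauge field causes no correction to the positions, scales or phases.

We turn to earlier work. The Cauchy problem for \eqref{eq:css} was studied in \cite{BBS,Huh13,LST,Lim}, small-data scattering in \cite{OP}, and the sharp threshold for global existence in \cite{Ata}. Finer information on large solutions has mostly been obtained under equivariant symmetry. This includes the dynamics below and at the soliton mass \cite{LS,LL} and constructions of blow-up solutions \cite{KK,KKO1}. In that class Kim, Kwon and Oh \cite{KKO2} proved soliton resolution for weighted data, and found that \emph{at most one} soliton can appear. They pointed out \cite[Remark~1.3]{KKO2} that spatially separated solitons might coexist once the symmetry is dropped, and left this open. To our knowledge, no such solution has been constructed before.

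For other equations, the construction of multi-solitons by backward estimates and compactness is due to Merle \cite{Mer}, Martel \cite{Mar} and Martel--Merle \cite{MM1}, and we follow that outline. Interactions of power type were treated in \cite{KMR,MM2} by means of refined approximate solutions and coercivity of the linearized energy. For the Calogero--Moser derivative NLS, which is also self-dual, multi-solitons come from a Lax pair \cite{GL}. The solitons of \eqref{eq:css} have frequency zero, so there is no spectral gap. They also have many moduli, and their tails reach the other solitons with a strength that is exactly critical for the energy method.

Our proof avoids linearization. In \cite{ALN}, the Aharonov--Casher factorization \cite{AC} is used to write a zero-energy state as $e^{-\Phi}W$, where $W$ is a Wronskian and $\Phi$ is the logarithmic superpotential of the state's own density. We freeze the polynomial, but take for $\Phi$ the superpotential of the \emph{unknown solution}. Let $(P_k,Q_k,W_k)$ be the polynomials of $S_k$. The Wronskian associated with the rational function $\sum_kQ_k/P_k$ is $\sum_kW_k\prod_{j\ne k}P_j^2$, and we boost each term of this sum with its own velocity. The resulting functions $\tau_k$ satisfy $D_+\tau_k=\frac\ii2v_k\tau_k$ exactly, and they solve the linear equation satisfied by $u$ up to an explicit multiplier (Lemma~\ref{lem:exact}).

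Two more ingredients close the estimates. First, we remove from the tail of each soliton a thin strip around every other soliton, aligned with the relative velocity. This gains a power of $t$ over the critical size and makes scattering theory unnecessary. Second, we localize the energy with a monotone velocity field, in the spirit of Graf \cite{Gra}, chosen so that the backward growth rate is almost that of the free equation (Lemma~\ref{lem:field}). We also use that $D_+u$ and $u$ solve the same linear equation, which is the conjugation identity of \cite{KKO1}, and we bound the transport of mass by the energy, as in \cite{Ban}.

\begin{remark}[Flux quantization]
The $j$-th soliton carries $2n_j$ flux units, so $e^{-\Phi}$ has a factor of size $|z-v_jt|^{-2n_j}$ away from it. The polynomial $P_j^2$ cancels this factor. It is the quantization of flux that makes the cancellation possible with a single-valued holomorphic function.
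\end{remark}

\begin{remark}[Scope]
The exponent $1/10$ is not claimed to be optimal. We do not address uniqueness of $u$, or solutions with a radiation term.
\end{remark}

\subsection{The multi-point blow-up problem}

If $u$ solves \eqref{eq:css} for large positive times, then
\begin{equation}\label{eq:pc}
\tilde u(t,x)=\frac1{|t|}\,e^{-\ii|x|^2/(4|t|)}\,u\Big(\frac1{|t|},\frac x{|t|}\Big)
\end{equation}
solves it for small $t<0$; see \cite{JP2,Huh09}. A single soliton is thereby turned into an explicit blow-up solution, whose energy may be infinite. Our second result determines which configurations can occur at finite energy.

\begin{maintheorem}[Multi-point blow-up]\label{thm:blowup}
Let $S_1,\dots,S_N$ be solitons of degrees $n_1,\dots,n_N$, and let $p_1,\dots,p_N\in\R^2$ be pairwise distinct. The following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item There are $t_0<0$ and a solution $u\in C([t_0,0);H^1)$ of \eqref{eq:css} such that
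\begin{equation}\label{eq:blow}
\lim_{t\uparrow0}\Big\|u(t,x)-\sum_{k=1}^N\frac{e^{-\ii|x-p_k|^2/(4|t|)}}{|t|}\,S_k\Big(\frac{x-p_k}{|t|}\Big)\Big\|_{L^2_x}=0 .
\end{equation}
\item For every $k$ we have $|x|S_k\in L^2$, that is, $\deg W_k\le2n_k-3$.
\end{enumerate}
\end{maintheorem}

The proof is given in Section~\ref{sec:blowup}. This is the counterpart of Merle's theorem \cite{Mer} on blow-up at $N$ points for the mass-critical NLS. The blow-up solutions of \cite{Huh09,KK,KKO1} concentrate at a single point. For radial solutions, the obstruction in (ii) also follows from the bound on the blow-up speed in \cite[Theorem~1.1]{KKO2}.

\section{Multi-solitons}\label{sec:multi}

The proof of Theorem~\ref{thm:multi} is organized as follows.
\begin{itemize}
\item We rewrite \eqref{eq:css} in factorized form and collect its identities.
\item We define the Wronskian ansatz and compute the equation it satisfies.
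\item We construct the velocity field and differentiate the localized energy.
\item We solve backward from a large time $T$, prove bounds uniform in $T$, and let $T\to\infty$.
\end{itemize}

\subsection{Preliminary observations}

We write $\|\cdot\|_p$ for the $L^p(\R^2)$ norm, $\|\cdot\|=\|\cdot\|_2$, $\la f,g\ra=\int f\bar g$, $\la z\ra=(1+|z|^2)^{1/2}$ and $\partial_\pm=\partial_1\pm\ii\partial_2$. We rely on the following Cauchy theory.

\begin{theorem}[Lim \cite{Lim}, Huh \cite{Huh13}]\label{thm:lwp}
For every $M>0$ there is a time $T_M>0$ such that data of $H^1$ norm at most $M$ generate a solution in $C([-T_M,T_M];H^1)$. Mass and energy are conserved, and $H^s$ regularity, $s\ge1$, persists as long as the $H^1$ norm stays bounded. Any two such solutions satisfy $\|u(t)-u'(t)\|\le C_M\|u(0)-u'(0)\|$ for $|t|\le T_M$. Solutions are unique in $L^\infty_tH^1$.
\end{theorem}

Define the Cauchy transform and the superpotential by
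\[
\cC f:=\frac1{2\pi z}*f,\qquad \Phi[f]:=\frac1{4\pi}\log|\cdot|*f .
\]
Then $\partial_+\cC f=f$, $\Delta\Phi[f]=\frac12f$ and $\partial_-\Phi[f]=\frac12\cC f$. The Hardy--Littlewood--Sobolev and H\"older inequalities give
\begin{equation}\label{eq:hls}
\|\cC f\|_4\lesssim\|f\|_{4/3},\qquad \|\cC f\|_\infty\lesssim\|f\|_1+\|f\|_3 .
\end{equation}
For a soliton we have
\begin{equation}\label{eq:solpot}
\Phi[|S|^2]=\log(|P|^2+|Q|^2),
\end{equation}
since both sides have Laplacian $\frac12|S|^2$ and equal $2n\log|z|+o(1)$ at infinity.

For a real function $\sigma$ with $\la x\ra\sigma\in L^1$ and $\int\sigma=0$, let $\|\sigma\|_*$ be the supremum of $\int f\sigma$ over all real $1$-Lipschitz functions $f$. By approximation it suffices to take $f\in C_c^\infty$. Clearly $\|\sigma\|_*\le\int|x||\sigma|$.

\begin{lemma}[Superpotential of a neutral density]\label{lem:pot}
We have $\|\Phi[\sigma]\|_\infty\lesssim\|\sigma\|_*^{1/2}\|\sigma\|^{1/2}$.
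\end{lemma}
\begin{proof}
Write $\log|x|=\log\max(|x|,r)-\log_+(r/|x|)$. The first term is $r^{-1}$-Lipschitz, and the second has $L^2$ norm proportional to $r$. Hence $\|\Phi[\sigma]\|_\infty\lesssim r^{-1}\|\sigma\|_*+r\|\sigma\|$, and we optimize in $r$.
\end{proof}

\subsection{Supersymmetric identities}

Given a solution $u$, put $\varrho=|u|^2$, $\Phi=\Phi[\varrho]$ and $J=-2\ii\bar uD_+u$. We call $u$ \textbf{regular} if it is continuous in time with values in every $H^s$ and $|x|\varrho\in L^1$ at one time. The last property then holds at all times, by \eqref{eq:cont} below. We have $\bA=-\nabla^\perp\Phi$, and therefore
\[
D_\pm=\partial_\pm\pm\partial_\pm\Phi,\qquad D_+^*=-D_-,\qquad [D_-,D_+]=\varrho,\qquad D_-D_+=D\cdot D+\tfrac12\varrho .
\]
With $V:=A_0-\frac12\varrho$, the first equation in \eqref{eq:css} reads
\[
\cL u=0,\qquad \cL:=\partial_t+\ii V-\ii D_-D_+ .
\]
Since $\bar uD_+u=\frac12\partial_+\varrho+\ii\Im(\bar uDu)$, the last equation in \eqref{eq:css} reads $\partial_+(-\partial_t\Phi+\ii V)=\frac12J$, that is,
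\begin{equation}\label{eq:gauge}
-\partial_t\Phi+\ii V=\tfrac12\cC J .
\end{equation}
For regular solutions, $\nabla\Phi$, $\partial_t\Phi$ and $V$ are bounded together with their spatial derivatives, locally uniformly in time.

\begin{lemma}[Factorized equation]\label{lem:id}
Let $u$ be a regular solution. Then $\cL D_+u=0$. For smooth $F,f,b$ we have $D_+(e^{-\Phi}F)=e^{-\Phi}\partial_+F$ and
\begin{gather}
\cL(e^{-\Phi}F)=e^{-\Phi}\big(\partial_tF-\ii\Delta F+\ii(\cC\varrho)\partial_+F+\tfrac12(\cC J)F\big),\label{eq:conj}\\
\cL(bf)=b\cL f+(\partial_tb-\ii\Delta b)f-2\ii\nabla b\cdot Df,\label{eq:leib}\\
\partial_t|f|^2+\div(-2\ii\bar fD_+f)=2\Re(\bar f\cL f).\label{eq:cont}
\end{gather}
If $f\in H^2$ and $b$ is real with $b,\nabla b,\Delta b$ bounded, then
\begin{equation}\label{eq:bogo}
\int b\big(|Df|^2-|D_+f|^2\big)=\frac12\int(b\varrho+\Delta b)|f|^2+\Re\int(\partial_-b)\bar fD_+f .
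\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:gauge}, $[\partial_t+\ii V,D_+]=-\frac12J=\ii\bar uD_+u$. Also $[-\ii D_-D_+,D_+]=-\ii\varrho D_+$. These two terms cancel when applied to $u$, so $\cL D_+u=0$.

Next, $e^{\Phi}D_+e^{-\Phi}=\partial_+$ and $e^{\Phi}D_-e^{-\Phi}=\partial_--\cC\varrho$. Together with \eqref{eq:gauge} this gives \eqref{eq:conj}. Formula \eqref{eq:leib} is the Leibniz rule, and \eqref{eq:cont} follows from $\partial_-(\bar fg)=\overline{D_+f}\,g+\bar fD_-g$ with $g=D_+f$.

Finally, integration by parts gives
\[
\int b|D_-f|^2=-\int(\partial_+b)\bar fD_-f-\int b\bar fD_-D_+f+\int b\varrho|f|^2 .
\]
Insert $\bar fD_-f=\partial_-|f|^2-f\overline{D_+f}$ in the first term, and integrate by parts once more in the first two terms. The right side becomes
\[
\int b|D_+f|^2+\int(b\varrho+\Delta b)|f|^2+2\Re\int(\partial_-b)\bar fD_+f .
\]
Since $2|Df|^2=|D_+f|^2+|D_-f|^2$, this proves \eqref{eq:bogo}.
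\end{proof}

\subsection{The Wronskian ansatz}

Fix the solitons and the velocities. We may assume $N\ge2$, and $t$ is always large. Put $z_k=z-v_kt$. From now on $S_k,P_k,Q_k,W_k$ are evaluated at $z_k$. Define
\[
\varrho_k:=|S_k|^2,\qquad \varrho_0:=\sum_{k}\varrho_k,\qquad
\Pi_k:=c_k\prod_{j\ne k}\frac{P_j^2}{|P_j|^2+|Q_j|^2},
\]
where $c_k:=\prod_{j\ne k}\big(|v_k-v_j|/(v_k-v_j)\big)^{2n_j}$ is a unimodular constant.

We now cut the strips out of the tails. Let $\beta\in C_c^\infty((-2,2);[0,1])$ equal $1$ on $[-1,1]$, and set
\[
\ell:=\tfrac18\min_{j\ne k}|v_j-v_k|,\qquad h:=t^{3/4}.
\]
With $e_{jk}$ the unit vector in the direction of $v_j-v_k$, define
\[
\chi_k:=\prod_{j\ne k}\Big(1-\beta\Big(\frac{e_{jk}\cdot z_j}{\ell t}\Big)\beta\Big(\frac{e_{jk}^\perp\cdot z_j}{h}\Big)\Big),\qquad
U:=\sum_k\chi_k\Pi_kR_k .
\]
The function $\chi_k$ is supported in
\[
\Omega_k:=\{x:\ |z_j|\ge h\text{ for all }j\ne k\}.
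\]
The support $\Sigma_k$ of $1-\chi_k$ has area $O(th)=O(t^{7/4})$. It lies in $\bigcup_{j\ne k}\{|z_j|\le3\ell t\}$, so $|z_k|\ge\ell t$ on it. The derivative $\partial_t+v_k\cdot\nabla$ annihilates $e_{jk}^\perp\cdot z_j$, and each spatial derivative of $\chi_k$ costs at most $h^{-1}$. Hence
\begin{equation}\label{eq:cut}
|\nabla b|\lesssim t^{-3/4},\qquad |\Delta b|+|(\partial_t+v_k\cdot\nabla)b|\lesssim t^{-1}\qquad\text{for } b\in\{\chi_k,\partial_+\chi_k\}.
\end{equation}

\begin{lemma}[The frozen profile]\label{lem:U}
We have $|\Pi_k|\le1$, $\|\nabla\Pi_k\|_4\lesssim1$ and
\[
\big||U|^2-\varrho_0\big|\lesssim(t+|x|)^{-2}\sum_k\la z_k\ra^{-2},\qquad
\Big\|U-\sum_kR_k\Big\|_{H^1}\lesssim t^{-1/2}.
\]
\end{lemma}
\begin{proof}
Since $\deg Q_j<\deg P_j$, we have
\[
0\le1-|\Pi_k|^2\lesssim\sum_{j\ne k}\la z_j\ra^{-2},\qquad |\nabla\Pi_k|\lesssim\sum_{j\ne k}\la z_j\ra^{-1}.
\]
Thus each of $(1-|\Pi_k|^2)\varrho_k$, $(1-\chi_k^2)\varrho_k$ and $|S_jS_k|$ with $j\ne k$ is bounded by a multiple of $\sum_{j\ne k}\la z_j\ra^{-2}\la z_k\ra^{-2}$. As $\max(|z_j|,|z_k|)\gtrsim t+|x|$, the pointwise bound follows.

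The choice of $c_k$ gives $|\Pi_k-1|\lesssim\min(1,\la z_k\ra/t)$. Therefore $\|(\Pi_k-1)R_k\|_{H^1}\lesssim t^{-1}\sqrt{\log t}$. Also $\|(1-\chi_k)\Pi_kR_k\|_{H^1}\lesssim t^{-2}|\Sigma_k|^{1/2}\lesssim t^{-9/8}$.
\end{proof}

Now let $u$ be a regular solution with $\int\varrho=\int\varrho_0$. We put
\[
\sigma:=\varrho-\varrho_0,\qquad \Gamma:=\Phi[\sigma],
\]
and define the ansatz
\begin{equation}\label{eq:tau}
\tau_k:=e^{-\Phi}\,c_ke^{\ii\vartheta_k}\,W_k\prod_{j\ne k}P_j^2=e^{-\Gamma}\Pi_kR_k .
\end{equation}
The second equality follows from \eqref{eq:solpot}.

\begin{lemma}[Equation for the ansatz]\label{lem:exact}
We have $D_+\tau_k=\frac\ii2v_k\tau_k$. On $\Omega_k$ we have $\cL\tau_k=m_k\tau_k$, where
\begin{equation}\label{eq:mk}
m_k=\frac1{\sqrt2}\sum_{j\ne k}(v_k-v_j)\frac{\overline{Q_j}S_j}{P_j}+\frac12\,\cC\Big(J-\sum_jv_j\varrho_j-v_k\sigma\Big).
\end{equation}
\end{lemma}
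\begin{proof}
The function $F=e^{\Phi}\tau_k$ is $e^{\ii\vartheta_k}$ times a polynomial in $z$, and it does not involve $u$. We compute
\[
\partial_+F=\tfrac\ii2v_kF,\qquad \partial_tF-\ii\Delta F=2F\sum_{j\ne k}(v_k-v_j)\frac{P_j'}{P_j}.
\]
By \eqref{eq:conj}, $\cL\tau_k=m_k\tau_k$ with $m_k=2\sum_{j\ne k}(v_k-v_j)P_j'/P_j+\frac12\cC(J-v_k\varrho)$. Now write
\[
J-v_k\varrho=\sum_j(v_j-v_k)\varrho_j+\Big(J-\sum_jv_j\varrho_j-v_k\sigma\Big).
\]
By \eqref{eq:solpot},
\[
\frac{P_j'}{P_j}-\frac14\cC\varrho_j=\frac{P_j'}{P_j}-\frac{P_j'\overline{P_j}+Q_j'\overline{Q_j}}{|P_j|^2+|Q_j|^2}=\frac{\overline{Q_j}S_j}{\sqrt8\,P_j},
\]
and \eqref{eq:mk} follows.
\end{proof}

\subsection{The localized energy}

For a real symmetric matrix $H$ and $G\in\C^2$ we write $H[G]=\sum_{a,b}H_{ab}G_a\overline{G_b}$.

\begin{lemma}[Velocity field]\label{lem:field}
For every $\eta\in(0,1)$ there are $\delta\in(0,\ell)$ and a real $\psi\in C^\infty(\R^2)$ such that
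\[
\Psi(y):=y-\nabla\psi,\qquad H:=\nabla\Psi=I-\nabla^2\psi,\qquad \omega^2:=2\psi-|\nabla\psi|^2
\]
have the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\Psi=v_k$, $H=0$ and $\omega^2=0$ for $|y-v_k|\le\delta$.
\item $H\ge0$ and $\omega^2\ge0$. The functions $\Psi$ and $\omega^2$ are bounded together with all their derivatives, and $Hy$ has compact support.
\item For all $y\in\R^2$, $G\in\C^2$ and $c\in\C$,
\[
H[G-c\nabla\psi]\le(1+3\eta)\big(|G|^2+\omega^2|c|^2\big)+8\eta\delta^2|c|^2 .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\kappa$ be smooth and nondecreasing, with $\kappa=0$ on $[0,1]$, $\kappa=1$ on $[2,\infty)$ and $\kappa'\le2$. Let $\zeta$ be smooth, concave and nondecreasing on $[0,\infty)$, with $0\le\zeta(r)\le r$ and $\zeta=1$ on $[2,\infty)$. Put
\[
\phi(r):=\zeta\Big(\frac\eta8\Big(\frac r\delta\Big)^{\eta}\Big)\kappa\Big(\frac r\delta\Big),\qquad s(r):=\int_0^r(1-\phi).
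\]
Then $\phi$ is nondecreasing, vanishes on $[0,\delta]$, and equals $1$ for $r\ge r_0:=\delta(16/\eta)^{1/\eta}$. Concavity gives $r\zeta'(r)\le\zeta(r)$, so that
\begin{equation}\label{eq:phi}
r\phi'\le\eta\phi+\eta\mathbf 1_{[\delta,2\delta]} .
\end{equation}
Choose $\delta$ so that $r_0<\ell$, and choose $L>r_0+\max_k|v_k|$. We define $\psi$ on three kinds of regions.
\begin{itemize}
\item In the \emph{well} $r=|y-v_k|\le r_0$, let $\psi=\frac12s(r)^2$.
\item In the \emph{far region} $r=|y|\ge L$, let $\psi(r)$ solve $\psi''=\kappa(r/L)$ with $\psi(L)=\frac12s(r_0)^2$ and $\psi'(L)=0$.
\item Elsewhere, let $\psi=\frac12s(r_0)^2$.
\end{itemize}
This function is smooth and satisfies (i). For $|y|\ge2L$, $\Psi$ is a constant multiple of $y/|y|$. There $Hy=0$ and $\nabla\omega^2=2H\nabla\psi=0$. This proves the second sentence of (ii).

Where $\psi$ is constant, the remaining claims are trivial. In the other regions $0\le\psi'\le r$, so the tangential eigenvalue $1-\psi'/r$ of $H$ lies in $[0,1]$. It remains to consider the radial direction. Put $\lambda=s'^2$ in a well, and $\lambda=\kappa(r/L)$ in the far region. In both cases $\lambda\in[0,1]$ and
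\begin{equation}\label{eq:lam}
\psi'^2\le2\lambda\psi .
\end{equation}
Indeed, this is an equality in a well, and in the far region $\psi'^2=\int_L^r2\psi'\psi''\le2\lambda\psi$ because $\kappa$ is nondecreasing. In particular $\omega^2\ge0$.

Let $G_r$ be the radial component of $G$ and put $q=G_r-c\psi'$. By \eqref{eq:lam},
\[
|G_r|^2+\omega^2|c|^2=|q|^2+2\psi'\Re(q\bar c)+2\psi|c|^2\ge(1-\lambda)|q|^2 .
\]
In the far region the radial eigenvalue of $H$ is $1-\lambda$, and (iii) follows. In a well it is $1-\lambda+s\phi'\ge0$. Since $s\le r$ and $\phi\le1-\lambda$, \eqref{eq:phi} bounds it by $(1+\eta)(1-\lambda)+\eta\mathbf 1_{[\delta,2\delta]}$. For $r\le2\delta$ we have $|q|^2\le2|G_r|^2+8\delta^2|c|^2$. This gives (iii).
\end{proof}

From now on, the functions in Lemma~\ref{lem:field} and their $y$-derivatives are evaluated at $y=x/t$. Thus $\Psi=v_k$ where $|z_k|\le\delta t$. Let $u$ be a regular solution, and let $\eps$ be $C^1$ in time with values in every $H^s$. Define
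\begin{gather*}
G_a:=D_a\eps-\tfrac\ii2\Psi_a\eps\quad(a=1,2),\qquad w:=G_1+\ii G_2=D_+\eps-\tfrac\ii2\Psi\eps,\\
\cF:=\|w\|^2+\tfrac14\|\omega\eps\|^2,\qquad g:=\cL D_+\eps-\tfrac\ii2\Psi\cL\eps .
\end{gather*}
For a bounded real Lipschitz function $b(t,x)$, \eqref{eq:cont} gives
\begin{equation}\label{eq:trans}
\frac{\dd}{\dd t}\int b|\eps|^2=\int(\partial_tb+\Psi\cdot\nabla b)|\eps|^2+2\Im\int(\partial_-b)\bar\eps w+2\Re\la\cL\eps,b\eps\ra .
\end{equation}
Since $\Psi$ is a gradient, it can be removed by a phase factor, and \eqref{eq:bogo} gives
\begin{equation}\label{eq:null}
\int b\big(|G|^2-|w|^2\big)=\frac12\int(b\varrho+\Delta b)|\eps|^2+\Re\int(\partial_-b)\bar\eps w .
\end{equation}

\begin{lemma}[Energy identity]\label{lem:energy}
We have
\begin{multline*}
t\cF'=-2\int H\big[G-\tfrac\ii2\eps\nabla\psi\big]+\int\tr H\,\big(|G|^2-|w|^2\big)-\frac1t\Re\la\eps\Delta\Psi,w\ra\\
+2t\Re\la g,w\ra+\frac t2\Re\la\cL\eps,\omega^2\eps\ra .
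\end{multline*}
\end{lemma}
\begin{proof}
Let $B:=H\nabla\psi=\frac12\nabla\omega^2$, viewed as a complex number, and let $HG:=\sum_a(H_{a1}+\ii H_{a2})G_a$. We have $\partial_t\Psi=-t^{-1}Hy$ and $y=\Psi+\nabla\psi$. Hence \eqref{eq:leib} yields
\[
\cL w=g-\frac1t\Big(HG-\frac\ii2B\eps\Big)-\frac1{2t^2}\eps\Delta\Psi .
\]
Since $H$ is symmetric, $\Re(HG\,\bar w)=H[G]+\frac12\tr H\,(|w|^2-|G|^2)$. As $\frac{\dd}{\dd t}\|w\|^2=2\Re\la\cL w,w\ra$, we obtain
\begin{multline*}
t\frac{\dd}{\dd t}\|w\|^2=-2\int H[G]+\int\tr H\,\big(|G|^2-|w|^2\big)+\Im\int\bar B\bar\eps w\\
-\frac1t\Re\la\eps\Delta\Psi,w\ra+2t\Re\la g,w\ra .
\end{multline*}
Next, \eqref{eq:trans} with $b=\frac14\omega^2$ gives
\[
\frac t4\frac{\dd}{\dd t}\|\omega\eps\|^2=-\frac12\int H[\nabla\psi]\,|\eps|^2+\Im\int\bar B\bar\eps w+\frac t2\Re\la\cL\eps,\omega^2\eps\ra .
\]
We have $\Im(\bar B\bar\eps w)=B\cdot\Im(\bar\eps G)+\frac12B^\perp\cdot\nabla|\eps|^2$, and the last term has integral zero because $B$ is a gradient. Now add the two identities and use
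\[
H\big[G-\tfrac\ii2\eps\nabla\psi\big]=H[G]-B\cdot\Im(\bar\eps G)+\tfrac14H[\nabla\psi]\,|\eps|^2 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:multi}}

Set $\alpha=1/10$. We will choose first a constant $K$, then $\eta$ (which fixes $\psi$ and $\delta$), and finally a large time $T_0$. The letter $C$ denotes constants that depend \emph{only on the solitons and their velocities}. Constants implicit in $\lesssim$ and $O(\cdot)$ may also depend on $K$ and $\eta$, but never on $t$, $T$ or $T_0$. By $o(1)$ we mean a quantity that tends to zero as $T_0\to\infty$, uniformly for $T_0\le t\le T$.

\subsubsection{The approximating solutions}

For $T>T_0$, let $u$ be the solution with
\[
u(T)=\mu_TU(T),
\]
where $\mu_T>0$ is chosen so that $\int\varrho=\int\varrho_0$. This solution is regular. Put
\begin{gather*}
\eps:=u-\sum_k\chi_k\tau_k=u-e^{-\Gamma}U,\qquad d:=\min_k|z_k|,\qquad \varphi:=\min(d,\delta t),\\
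Y:=\|\eps\|+\|\varphi\eps\|+\|\sigma\|_* .
\end{gather*}
By Lemma~\ref{lem:pot}, $\Gamma$ is bounded at each time. Hence $\eps$ has the regularity required in Lemma~\ref{lem:energy}.

\begin{proposition}[Uniform estimates]\label{prop:unif}
There are $K,\eta,T_0$ such that, for every $T>T_0$, the solution $u$ exists on $[T_0,T]$ and satisfies there
\begin{equation}\label{eq:boot}
\cF\le t^{-2-2\alpha},\qquad Y\le Kt^{-\alpha},\qquad \|\Gamma\|_\infty\le1,
\end{equation}
as well as $\|u-\sum_kR_k\|_{H^1}\lesssim t^{-\alpha}$.
\end{proposition}

We begin with the time $T$. By Lemma~\ref{lem:U}, $\mu_T=1+O(T^{-2}\log T)$ and
\[
\|\sigma(T)\|_{4/3}+\|\sigma(T)\|\lesssim T^{-2}\log T,\qquad \|\sigma(T)\|_*\lesssim T^{-1}\log T .
\]
Lemma~\ref{lem:pot} and \eqref{eq:hls} then give
\begin{equation}\label{eq:GammaT}
\|\Gamma(T)\|_\infty\lesssim T^{-3/2}\log T,\qquad \|\nabla\Gamma(T)\|_4\lesssim T^{-2}\log T .
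\end{equation}
At time $T$ we have $\eps=(\mu_T-e^{-\Gamma})U$, with $U$ bounded in $H^1$ and $\bA$ bounded in $L^4$. Therefore
\begin{equation}\label{eq:data}
\|\eps(T)\|+\|D_+\eps(T)\|\lesssim T^{-3/2}\log T,\qquad \cF(T)\lesssim T^{-3}\log^2T .
\end{equation}
In particular $Y(T)\lesssim T^{-1/2}\log T$, and \eqref{eq:boot} holds strictly at $t=T$.

Assume now that $u$ exists and satisfies \eqref{eq:boot} on some interval $[T_*,T]\subset[T_0,T]$. We will prove the $H^1$ estimate on this interval, and show that all three inequalities in \eqref{eq:boot} are strict there. The quantities involved are continuous in time, so Theorem~\ref{thm:lwp} then yields the proposition.

\subsubsection{Consequences of the bootstrap bounds}

We have $|\tau_k|\le e|S_k|$, so $\varrho\le C+2|\eps|^2$. Use \eqref{eq:null} with $b=1$, the Gagliardo--Nirenberg inequality and the diamagnetic inequality $|\nabla|\eps||\le|G|$. This gives
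\[
\|G\|^2\le\|w\|^2+C\|\eps\|^2+C\|\eps\|^2\|G\|^2 .
\]
For large $T_0$ it follows that $\|G\|\lesssim t^{-\alpha}$, and hence $\|\eps\|_p\lesssim t^{-\alpha}$ for $2\le p<\infty$. By \eqref{eq:hls} we conclude that
\begin{equation}\label{eq:H1}
\|u\|+\|u\|_4\le C,\qquad \|\bA\|_4+\|\bA\|_\infty\lesssim1,\qquad \|\eps\|_{H^1}\lesssim t^{-\alpha}.
\end{equation}
For $1\le r\le\delta t$, the function $\min(1,(2d/r-1)_+)\,\eps$ has $L^2$ norm $O(t^{-\alpha}/r)$ and $H^1$ norm $O(t^{-\alpha})$. The Gagliardo--Nirenberg inequality therefore gives
\begin{equation}\label{eq:ext}
\|\eps\|_{L^p(d\ge r)}\lesssim t^{-\alpha}r^{-2/p},\qquad 2\le p<\infty .
\end{equation}

Next, decompose
\[
\sigma=\big(|u|^2-e^{-2\Gamma}|U|^2\big)+\big(e^{-2\Gamma}-1\big)|U|^2+\big(|U|^2-\varrho_0\big).
\]
This shows that $\|\sigma\|+\|\sigma\|_{4/3}\lesssim t^{-\alpha}+\|\Gamma\|_\infty$. Lemma~\ref{lem:pot} then gives $\|\Gamma\|_\infty^2\lesssim t^{-\alpha}(t^{-\alpha}+\|\Gamma\|_\infty)$, so that
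\begin{equation}\label{eq:Gamma}
\|\Gamma\|_\infty+\|\nabla\Gamma\|_4\lesssim t^{-\alpha}.
\end{equation}
This improves the third bound in \eqref{eq:boot}. Since
\[
u-\sum_kR_k=\eps+(e^{-\Gamma}-1)U+\Big(U-\sum_kR_k\Big),
\]
the $H^1$ estimate of Proposition~\ref{prop:unif} follows from \eqref{eq:H1}, \eqref{eq:Gamma} and Lemma~\ref{lem:U}.

\subsubsection{The source terms}

Define the current defect
\[
\cJ:=J-\sum_jv_j\varrho_j-\Psi\sigma .
\]
By \eqref{eq:cont} with $f=u$,
\begin{equation}\label{eq:sigma}
\partial_t\sigma+\div(\Psi\sigma+\cJ)=0 .
\end{equation}

\begin{lemma}\label{lem:source}
If \eqref{eq:boot} holds and $T_0$ is large, then
\begin{gather}
\|\cJ\|_1+\|\cJ\|_{4/3}+\|m_k\|_{L^4(\Omega_k)}+\|(1+\varphi)\cL\eps\|\le Ct^{-1-\alpha},\label{eq:s1}\\
\|g\|+\|\omega\cL\eps\|\lesssim t^{-17/8}.\label{eq:s2}
\end{gather}
\end{lemma}
\begin{proof}
\emph{The current defect.} By Lemma~\ref{lem:exact},
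\[
\cJ=-2\ii\bar u(w+q)+\sum_j(\Psi-v_j)\varrho_j,\qquad q:=\sum_k\Big(\frac\ii2(v_k-\Psi)\chi_k+\partial_+\chi_k\Big)\tau_k .
\]
The $k$-th term of $q$ vanishes for $|z_k|<\delta t$, so $|q|\lesssim(t+|x|)^{-2}$. Consequently
\[
\|\bar uq\|_{4/3}\le\|u\|\,\|q\|_4\lesssim t^{-3/2},\qquad
\|\bar uq\|_1\le\|(1+\varphi)u\|\,\Big\|\frac q{1+\varphi}\Big\|\lesssim t^{-2}\log t .
\]
Here we used $\|(1+\varphi)u\|^2\lesssim\log t$, which follows from \eqref{eq:boot} and the decay of the solitons. The functions $(\Psi-v_j)\varrho_j$ are $O(t^{-2})$ in $L^1\cap L^{4/3}$. Finally, $\|\bar uw\|_1+\|\bar uw\|_{4/3}\le C\|w\|$ by \eqref{eq:H1}. This proves the bound on $\cJ$.

\emph{The multiplier.} The sum in \eqref{eq:mk} is $O(\sum_{j\ne k}|z_j|^{-3})$ on $\Omega_k$, so its norm in $L^4(\Omega_k)$ is $O(h^{-5/2})$. The rest of $m_k$ is $\frac12\cC\cJ+\frac12\cC((\Psi-v_k)\sigma)$, and $\|\cC\cJ\|_4\le Ct^{-1-\alpha}$. Put $\beta_j=\beta(4|z_j|/h)$. Since $h\le\delta t$,
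\[
(\Psi-v_k)\sigma=\sum_{j\ne k}(v_j-v_k)\beta_j\sigma+(\Psi-v_k)\Big(1-\sum_j\beta_j\Big)\sigma .
\]
If $|z_j(x)|\ge h$, the function $x'\mapsto\beta_j(x')/(z-z')$ has Lipschitz constant $O(h^{-1}|z_j(x)|^{-1})$. Hence
\[
\|\cC(\beta_j\sigma)\|_{L^4(\Omega_k)}\lesssim h^{-3/2}\|\sigma\|_*\lesssim h^{-3/2}\qquad(j\ne k).
\]
The last term of the decomposition is supported in $\{d\ge h/4\}$. Since $|\sigma|\lesssim\sum_j\la z_j\ra^{-4}+|\eps|^2$, \eqref{eq:ext} with $p=8/3$ shows that its $L^{4/3}$ norm is $O(h^{-3/2})$. By \eqref{eq:hls}, so is the $L^4$ norm of its Cauchy transform. As $h^{-3/2}=t^{-9/8}$ and $9/8>1+\alpha$, the bound on $m_k$ follows.

\emph{The cutoffs.} Let $b\in\{\chi_k,\partial_+\chi_k\}$. By \eqref{eq:leib},
\[
\cL(b\tau_k)-bm_k\tau_k=(\partial_tb+v_k\cdot\nabla b-\ii\Delta b)\tau_k-2\ii\sum_a\partial_ab\,\big(D_a-\tfrac\ii2(v_k)_a\big)\tau_k .
\]
The right side is supported in $\Sigma_k$, where $|\tau_k|\lesssim t^{-2}$. By \eqref{eq:tau},
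\begin{multline*}
\big\|\big(D_a-\tfrac\ii2(v_k)_a\big)\tau_k\big\|_{L^2(\Sigma_k)}\\
\lesssim\big(\|\bA\|_4+\|\nabla\Gamma\|_4+\|\nabla\Pi_k\|_4\big)\|S_k\|_{L^4(\Sigma_k)}+\|\nabla S_k\|_{L^2(\Sigma_k)}\lesssim t^{-3/2}.
\end{multline*}
Together with \eqref{eq:cut} and $|\Sigma_k|^{1/2}\lesssim t^{7/8}$, this gives
\begin{equation}\label{eq:hole}
\|\cL(b\tau_k)-bm_k\tau_k\|\lesssim t^{-1}t^{-2}t^{7/8}+t^{-3/4}t^{-3/2}\lesssim t^{-17/8}.
\end{equation}

\emph{Conclusion.} Since $\cL u=\cL D_+u=0$ and $D_+\tau_k=\frac\ii2v_k\tau_k$,
\[
\cL\eps=-\sum_k\cL(\chi_k\tau_k),\qquad
g=-\sum_k\Big(\frac\ii2(v_k-\Psi)\cL(\chi_k\tau_k)+\cL\big((\partial_+\chi_k)\tau_k\big)\Big).
\]
We have $\varphi\le\min(|z_k|,\delta t)$ and $\|(1+|z_k|)\tau_k\|_4\le C$. H\"older's inequality and \eqref{eq:hole} therefore give
\[
\|(1+\varphi)\cL\eps\|\le C\sum_k\|m_k\|_{L^4(\Omega_k)}+O(t^{-9/8}),
\]
which completes the proof of \eqref{eq:s1}. The functions $v_k-\Psi$, $\omega$ and $\partial_+\chi_k$ are bounded and vanish for $|z_k|<\delta t$. Moreover,
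\[
\|m_k\|_{L^4(\Omega_k)}\,\|\tau_k\|_{L^4(|z_k|\ge\delta t)}\lesssim t^{-5/2}.
\]
Hence \eqref{eq:s2} follows from \eqref{eq:hole}.
\end{proof}

\subsubsection{Closing the bootstrap}

Fix $t\in[T_*,T]$. We first estimate $Y(t)$. For $s\in[t,T]$ put $b(s,x)=\min(d(s,x),\delta t)$, so that $b\le\varphi(s,\cdot)$. Wherever $b<\delta t$, we have $b=|z_k|$ and $\Psi=v_k$ for some $k$. Hence $\partial_sb+\Psi\cdot\nabla b=0$ almost everywhere. Applying \eqref{eq:trans} with the weights $1$ and $b^2$ gives
\begin{equation}\label{eq:Y1}
\|\eps(t)\|+\|\varphi\eps(t)\|\le Y(T)+\int_t^T\big(2\|w\|+2\|(1+\varphi)\cL\eps\|\big)\,\dd s .
\end{equation}

Next let $f\in C_c^\infty$ be real and $1$-Lipschitz. Let $f_s$, $s\ge t$, solve $\partial_sf_s+\Psi\cdot\nabla f_s=0$ with $f_t=f$. Since $H\ge0$, the distance between two trajectories of $\Psi$ is nondecreasing in $s$. Hence each $f_s$ is $1$-Lipschitz. By \eqref{eq:sigma}, $\frac{\dd}{\dd s}\int f_s\sigma=\int\nabla f_s\cdot\cJ$, and therefore
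\begin{equation}\label{eq:Y2}
\|\sigma(t)\|_*\le\|\sigma(T)\|_*+\int_t^T\|\cJ\|_1\,\dd s .
\end{equation}
Now \eqref{eq:Y1}, \eqref{eq:Y2}, \eqref{eq:s1} and the bound on $Y(T)$ yield
\[
Y(t)\le(C_1+o(1))\,t^{-\alpha},
\]
where $C_1$ depends only on the solitons and their velocities. In particular, it is independent of $K$, $\eta$ and $\delta$. We fix $K:=2C_1$, which improves the second bound in \eqref{eq:boot}.

It remains to estimate $\cF$. Let $b=b(x/t)$, where the smooth real function $b(y)$ is bounded together with its derivatives and vanishes for $|y-v_k|\le\delta/2$, for all $k$. By \eqref{eq:null}, \eqref{eq:ext} and $\varrho\lesssim\sum_k\la z_k\ra^{-4}+|\eps|^2$,
\begin{align}
\Big|\int b\big(|G|^2-|w|^2\big)\Big|
&\lesssim\|\eps\|_{L^4(d\ge\delta t/2)}^4+t^{-2}\|\eps\|_{L^2(d\ge\delta t/2)}^2+t^{-1}\|\eps\|_{L^2(d\ge\delta t/2)}\|w\|\notag\\
&\lesssim t^{-2-4\alpha}.\label{eq:lot}
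\end{align}
With $b=\tr H$, this bounds the second term in Lemma~\ref{lem:energy}. The third term is $O(t^{-3-2\alpha})$. By \eqref{eq:s2}, the last two terms are $O(t^{-9/8}\cF^{1/2})=O(t^{-17/8-\alpha})$. Since $\alpha<1/8$, all four terms are $o(1)\,t^{-2-2\alpha}$.

The first term in Lemma~\ref{lem:energy} is an integral over $E:=\{d\ge\delta t\}$. Taking in \eqref{eq:lot} a function $0\le b\le1$ with $b=1$ on $E$, we find
\[
\int_E|G|^2\le\|w\|^2+O(t^{-2-4\alpha}).
\]
Also $\delta\|\eps\|_{L^2(E)}\le t^{-1}\|\varphi\eps\|\le Kt^{-1-\alpha}$. Lemma~\ref{lem:field}(iii) with $c=\frac\ii2\eps$ now gives
\[
-t\cF'\le\big(2+6\eta+4\eta K^2+o(1)\big)\,t^{-2-2\alpha}.
\]
We fix $\eta$ so that $6\eta+4\eta K^2\le\alpha$. Integrating from $t$ to $T$ and using \eqref{eq:data}, we obtain
\[
\cF(t)\le\Big(\frac{2+\alpha}{2+2\alpha}+o(1)\Big)\,t^{-2-2\alpha}.
\]
For large $T_0$ this improves the first bound in \eqref{eq:boot}. Proposition~\ref{prop:unif} is proved.\qed

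\subsubsection{Passage to the limit}

Let $u_n$ be the solutions of Proposition~\ref{prop:unif} for a sequence $T=T_n\to\infty$. They are bounded in $H^1$, uniformly in $n$ and $t\in[T_0,T_n]$. At time $T_0$,
\[
\int|x||u_n|^2\le\int|x|\varrho_0+\|\sigma\|_*
\]
is bounded in $n$. Hence a subsequence of $u_n(T_0)$ converges in $L^2$ to some element of $H^1$. Let $u$ be the solution with this value at $T_0$.

Apply Theorem~\ref{thm:lwp} on successive intervals of a fixed length. It shows that $u$ exists on $[T_0,\infty)$, and that $u_n(t)\to u(t)$ in $L^2$ and weakly in $H^1$ for every $t\ge T_0$. The estimate \eqref{eq:main} follows by weak lower semicontinuity. This proves Theorem~\ref{thm:multi}.\qed

\section{Multi-point blow-up}\label{sec:blowup}

Since $|S_k|$ is comparable to $|z|^{\deg W_k-2n_k}$ at infinity, the two conditions in Theorem~\ref{thm:blowup}(ii) agree. We prove the two implications separately and then list some examples.

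\subsection{Proof of Theorem~\ref{thm:blowup}}

\subsubsection{Sufficiency}

Assume (ii). For $N=1$, apply \eqref{eq:pc} to $R_1$ with $v_1=p_1$. For $N\ge2$, we perform the construction of Section~\ref{sec:multi} with $v_k=p_k$. For a solution $u$ as in Proposition~\ref{prop:unif}, set
\[
Z:=zu+2\ii tD_+u .
\]
By \eqref{eq:leib}, $\cL(zu)=-2\ii D_+u$. Since $\cL D_+u=0$, it follows that $\cL Z=0$.

At time $T$ we have $u=\mu_Te^{\Gamma}\sum_k\chi_k\tau_k$, so Lemma~\ref{lem:exact} gives
\[
Z(T)=\mu_T\sum_k\big(z_k\chi_k+2\ii T\partial_+\chi_k+2\ii T\chi_k\partial_+\Gamma\big)\Pi_kR_k .
\]
The three terms are bounded in $L^2$, uniformly in $T$, by (ii), \eqref{eq:cut} and \eqref{eq:GammaT} respectively.

We claim that $\|Z(t)\|$ is constant. We have $D_+Z=zD_+u+2\ii tD_+^2u$. Hence \eqref{eq:cont} with the weight $\beta(|x|/r)^2$ gives
\[
\Big|\frac{\dd}{\dd t}\|\beta(|x|/r)Z\|\Big|\lesssim\|D_+u\|_{L^2(|x|\ge r)}+\frac tr\|D_+^2u\| .
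\]
For fixed $T$, the right side tends to zero as $r\to\infty$, uniformly on $[T_0,T]$. This proves the claim.

The uniform bound on $\|Z(t)\|$ passes to the limit $T\to\infty$. So the solution $u$ of Theorem~\ref{thm:multi} satisfies $\||x|u(t)\|\lesssim t$. Its transform \eqref{eq:pc} is therefore a solution that is locally bounded in $H^1$ and continuous in $L^2$ on $[-1/T_0,0)$. By Theorem~\ref{thm:lwp} it is continuous in $H^1$. The transform preserves the $L^2$ norm and maps $R_k$ to the $k$-th term of the sum in \eqref{eq:blow}. Thus \eqref{eq:blow} follows from \eqref{eq:main}.

\subsubsection{Necessity}

Assume (i), and fix $k$ and $r>0$. Put $y=(x-p_k)/|t|$. Let $b$ be a radial function with $\nabla b(y)=\beta(|y|/r)\,y$; it is bounded. Define
\[
X(t):=\int b(y)\varrho\,\dd x,\qquad I(t):=\int\beta(|y|/r)\,|y|^2\varrho\,\dd x .
\]
The continuity equation $\partial_t\varrho+\div J=0$ holds for $H^1$ solutions. Together with $|J|=2|u||D_+u|$ and the conservation of energy, it gives
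\[
|t|X'(t)=\int\nabla b(y)\cdot(y\varrho+J)\,\dd x\ge I(t)-2\cE[u]^{1/2}I(t)^{1/2}.
\]
By \eqref{eq:blow}, $I(t)\to I_0:=\int\beta(|y|/r)|y|^2|S_k(y)|^2\,\dd y$ as $t\uparrow0$. If $I_0>4\cE[u]$, then $X'(t)\ge c/|t|$ near $t=0$ for some $c>0$. This is impossible, because $X$ is bounded. Letting $r\to\infty$, we conclude that
\[
\int|y|^2|S_k|^2\le4\cE[u]<\infty .
\]
This proves (ii).\qed

\subsection{Two families of examples}

\begin{corollary}[Unit vortices and vortex rings]
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Let $a_k\in\C$ and $\lambda_k\in\C\setminus\{0\}$ be arbitrary, and let the $v_k$ be pairwise distinct. Then \eqref{eq:css} has a solution of mass $8\pi N$ such that, as $t\to\infty$,
\[
u(t)-\sum_{k=1}^N\frac{\sqrt8\,\lambda_k\,e^{\ii\vartheta_k}}{|z-v_kt-a_k|^2+|\lambda_k|^2}\longrightarrow0\qquad\text{in }H^1 .
\]
\item Let $p_1,\dots,p_N$ be distinct points and let $n_1,\dots,n_N\ge2$ be integers. Then \eqref{eq:css} has a finite-energy solution on some interval $[t_0,0)$ with
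\[
|u(t)|^2\rightharpoonup\sum_{k=1}^N8\pi n_k\,\delta_{p_k}\qquad\text{as } t\uparrow0 .
\]
\end{enumerate}
\end{corollary}
\begin{proof}
For (i), take $(P_k,Q_k)=(z-a_k,\lambda_k)$ in Theorem~\ref{thm:multi}. For (ii), take $(P_k,Q_k)=(z^{n_k},1)$ in Theorem~\ref{thm:blowup}. Then $\deg W_k=n_k-1\le2n_k-3$.
\end{proof}

\begin{thebibliography}{KKO25}

\bibitem[AC79]{AC} Y. Aharonov and A. Casher, \emph{Ground state of a spin-$1/2$ charged particle in a two-dimensional magnetic field}, Phys. Rev. A \textbf{19} (1979), 2461--2462.

\bibitem[ALN24]{ALN} A. Ataei, D. Lundholm and D.-T. Nguyen, \emph{A generalized Liouville equation and magnetic stability}, arXiv:2404.09332.

\bibitem[Ata24]{Ata} A. Ataei, \emph{A sharp condition on global wellposedness of Chern--Simons--Schr\"odinger equation}, arXiv:2405.07315.

\bibitem[Ban04]{Ban} V. Banica, \emph{Remarks on the blow-up for the Schr\"odinger equation with critical mass on a plane domain}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{3} (2004), 139--170.

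\bibitem[BBS95]{BBS} L. Berg\'e, A. de Bouard and J.-C. Saut, \emph{Blowing up time-dependent solutions of the planar, Chern--Simons gauged nonlinear Schr\"odinger equation}, Nonlinearity \textbf{8} (1995), 235--253.

\bibitem[GL24]{GL} P. G\'erard and E. Lenzmann, \emph{The Calogero--Moser derivative nonlinear Schr\"odinger equation}, Comm. Pure Appl. Math. \textbf{77} (2024), 4008--4062.

\bibitem[Gra90]{Gra} G. M. Graf, \emph{Asymptotic completeness for $N$-body short-range quantum systems: a new proof}, Comm. Math. Phys. \textbf{132} (1990), 73--101.

\bibitem[Huh09]{Huh09} H. Huh, \emph{Blow-up solutions of the Chern--Simons--Schr\"odinger equations}, Nonlinearity \textbf{22} (2009), 967--974.

\bibitem[Huh13]{Huh13} H. Huh, \emph{Energy solution to the Chern--Simons--Schr\"odinger equations}, Abstr. Appl. Anal. (2013), Art. ID 590653.

\bibitem[JP90a]{JP1} R. Jackiw and S.-Y. Pi, \emph{Soliton solutions to the gauged nonlinear Schr\"odinger equation on the plane}, Phys. Rev. Lett. \textbf{64} (1990), 2969--2972.

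\bibitem[JP90b]{JP2} R. Jackiw and S.-Y. Pi, \emph{Classical and quantal nonrelativistic Chern--Simons theory}, Phys. Rev. D \textbf{42} (1990), 3500--3513.

\bibitem[KK23]{KK} K. Kim and S. Kwon, \emph{On pseudoconformal blow-up solutions to the self-dual Chern--Simons--Schr\"odinger equation: existence, uniqueness, and instability}, Mem. Amer. Math. Soc. \textbf{284} (2023).

\bibitem[KKO20]{KKO1} K. Kim, S. Kwon and S.-J. Oh, \emph{Blow-up dynamics for smooth finite energy radial data solutions to the self-dual Chern--Simons--Schr\"odinger equation}, arXiv:2010.03252.

\bibitem[KKO25]{KKO2} K. Kim, S. Kwon and S.-J. Oh, \emph{Soliton resolution for equivariant self-dual Chern--Simons--Schr\"odinger equation in weighted Sobolev class}, Amer. J. Math. (2025), arXiv:2202.07314.

\bibitem[KMR09]{KMR} J. Krieger, Y. Martel and P. Rapha\"el, \emph{Two-soliton solutions to the three-dimensional gravitational Hartree equation}, Comm. Pure Appl. Math. \textbf{62} (2009), 1501--1550.

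\bibitem[Lim18]{Lim} Z. M. Lim, \emph{Large data well-posedness in the energy space of the Chern--Simons--Schr\"odinger system}, J. Differential Equations \textbf{264} (2018), 2553--2597, arXiv:1512.06605.

\bibitem[LL20]{LL} Z. Li and B. Liu, \emph{On threshold solutions of equivariant Chern--Simons--Schr\"odinger equation}, arXiv:2010.09045.

\bibitem[LS16]{LS} B. Liu and P. Smith, \emph{Global wellposedness of the equivariant Chern--Simons--Schr\"odinger equation}, Rev. Mat. Iberoam. \textbf{32} (2016), 751--794.

\bibitem[LST14]{LST} B. Liu, P. Smith and D. Tataru, \emph{Local wellposedness of Chern--Simons--Schr\"odinger}, Int. Math. Res. Not. (2014), 6341--6398.

\bibitem[Mar05]{Mar} Y. Martel, \emph{Asymptotic $N$-soliton-like solutions of the subcritical and critical generalized Korteweg--de Vries equations}, Amer. J. Math. \textbf{127} (2005), 1103--1140.

\bibitem[Mer90]{Mer} F. Merle, \emph{Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity}, Comm. Math. Phys. \textbf{129} (1990), 223--240.

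\bibitem[MM06]{MM1} Y. Martel and F. Merle, \emph{Multi solitary waves for nonlinear Schr\"odinger equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{23} (2006), 849--864.

\bibitem[MM16]{MM2} Y. Martel and F. Merle, \emph{Construction of multi-solitons for the energy-critical wave equation in dimension 5}, Arch. Ration. Mech. Anal. \textbf{222} (2016), 1113--1160.

\bibitem[OP15]{OP} S.-J. Oh and F. Pusateri, \emph{Decay and scattering for the Chern--Simons--Schr\"odinger equations}, Int. Math. Res. Not. (2015), 13122--13147.

\end{thebibliography}

\end{document}
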